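\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\m}[1]{\mathbf{#1}}
\newcommand{\compP}{\textnormal{\textsf{P}}}
\newcommand{\compNP}{\textnormal{\textsf{NP}}}
\newcommand{\compEXPTIME}{\textnormal{\textsf{EXPTIME}}}
\newcommand{\minority}{\textnormal{\textsf{Minority}}^{\mathrm{Id}}}
\newcommand{\smp}{\textnormal{\textsf{SMP}}}
\newcommand{\sat}{\textnormal{\textsf{Sat}}}
\newcommand{\satid}{\sat^{\mathrm{Id}}}
\DeclareMathOperator{\Sg}{Sg}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\midr}{mid}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
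\newtheorem*{open-problem*}{Open problem}

\begin{document}

\title{Deciding the existence of minority terms in polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  We show that deciding if a finite idempotent algebra has a minority term is
  \compP-complete; the best previous upper bound was \compNP. The same is true
  of every consistent strong linear Maltsev condition that implies a cube
  term. The upper bound comes from a polynomial-time algorithm for the
  subpower membership problem for algebras with a cube term, and so for all
  finite Maltsev algebras, that allows the algebra to be part of the input.
  Neither idempotence nor the cube term can be dropped: it is
  \compEXPTIME-complete to decide if an arbitrary finite algebra has a
  minority (or Maltsev) term, and also to decide if a finite idempotent
  algebra has a ternary totally symmetric term.
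\end{abstract}

\maketitle

\section{Introduction}

To find out if a finite group has a term $m$ that satisfies
\begin{equation}\label{min-eq}
  m(y,x,x) \approx m(x,y,x) \approx m(x,x,y) \approx y,
\end{equation}
one only needs to square each of its elements. Such a term exists exactly when
all of the squares are trivial, and then $xyz$ will do.

A term that satisfies~(\ref{min-eq}) is called a \emph{minority term}. For
general algebras, looking at a few elements at a time is not enough. Kazda,
Opr\v{s}al, Valeriote, and Zhuk~\cite{KOVZ} constructed algebras with $4n$
elements that have no minority term although the equations~(\ref{min-eq}) can
be satisfied on any $n-1$ elements. These algebras are \emph{idempotent}, that
is, each basic operation satisfies $f(x,\dots,x)\approx x$. The main theorem
of~\cite{KOVZ} is that testing finite idempotent algebras for a minority term
is in \compNP. That paper leaves the exact complexity open, and it asks the
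same question about what it calls minority-majority terms.
Rooney~\cite{Rooney} later extended the \compNP{} bound to further Maltsev
conditions.

The proof in~\cite{KOVZ} is a reduction to the \emph{subpower membership
problem}, which asks if a given tuple is generated by other given tuples in a
power of a finite algebra. This problem can be
\compEXPTIME-complete~\cite{Kozik}. Idziak, Markovi\'c, McKenzie, Valeriote,
and Willard~\cite{IMMVW} asked if it is in \compP{} for every algebra with a
Maltsev term or, more generally, a cube term. It is in \compNP{} for these
algebras by results of Mayr~\cite{Mayr} and of Bulatov, Mayr, and
Szendrei~\cite{BMS}. Polynomial-time algorithms are known for groups and their
multilinear expansions, for supernilpotent Maltsev algebras~\cite{Mayr}, for
algebras with a cube term in residually small varieties~\cite{BMS}, and for
several classes of 2-nilpotent algebras~\cite{Kompatscher,FKR,Wynne}. The
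recent paper~\cite{Wynne}, which also gives the history, lists even the
2-nilpotent case as open.

In this paper we answer all of these questions. We show that subpower
membership is in \compP{} for algebras with a $k$-cube term, for each fixed
$k$, even when the algebra is part of the input (Theorem~\ref{thm:smp}). From
this we deduce that every consistent strong linear Maltsev condition that
implies a cube term is \compP-complete to decide for finite idempotent algebras
(Theorem~\ref{thm:main}). Minority terms and minority-majority terms are two
special cases.

We also show that the two main hypotheses are needed. Without idempotence, each
of these conditions is \compEXPTIME-complete (Theorem~\ref{thm:general}). Such
hardness was known for many other
conditions~\cite{FV,Horowitz}, but to our knowledge not for minority, Maltsev,
or majority terms. As for the cube term, Kazda and Valeriote~\cite{KV}
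conjectured that strong linear Maltsev conditions can always be tested in
polynomial time in idempotent algebras. We refute this by showing that having a
ternary totally symmetric term is \compEXPTIME-complete for them
(Theorem~\ref{thm:ts}). Hardness for idempotent algebras was previously known
for the non-linear condition of having a semilattice term~\cite{FNV}.

Our algorithm follows earlier ones~\cite{BD,IMMVW,Mayr,BMS} in describing a
subpower by its small projections and its forks. The difficulty has always been
to find the forks from a generating set. We look for them inside the minimal
sets of tame congruence theory, which in the relevant case are quasigroups, and
we show that these quasigroups can be computed with the help of permutation
groups. Basic algebraic notions are as in~\cite{Bergman}, and tame congruence
theory is as in~\cite{HM}.

\section{Formulation of the problems}

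Input algebras are finite and are given by the tables of their basic
operations, of which there are finitely many, at least one, and none nullary.
As in~\cite{KOVZ}, the size $\|\m A\|$ of $\m A$ is the total number of entries
in these tables. Inputs in which every algebra has one element are trivial and
we ignore them, so arities are at most logarithmic in the size of the input.

A \emph{strong Maltsev condition} $\Sigma$ is a finite set of equations in
operation symbols of positive arity. An algebra \emph{satisfies} $\Sigma$ if
the symbols can be interpreted by term operations so that the equations hold.
The condition is \emph{linear} if each side of each equation contains at most
one operation symbol. We call it \emph{consistent} if some finite idempotent
algebra with at least two elements satisfies it.

\begin{definition}
  For a strong Maltsev condition $\Sigma$, let $\sat(\Sigma)$ be the following
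  decision problem:
  \begin{itemize}
    \item INPUT: A finite algebra $\m A$.
    \item QUESTION: Does $\m A$ satisfy $\Sigma$?
  \end{itemize}
  Its restriction to idempotent algebras is denoted by $\satid(\Sigma)$, and by
  $\minority$ when $\Sigma$ is~(\ref{min-eq}).
\end{definition}

All of these problems are in \compEXPTIME, since the term operations of a fixed
arity can be listed in exponential time.

For $k\ge 2$, a \emph{$k$-cube term} is a term $c$ that satisfies $k$ equations
of the form $c(u_1,\dots,u_r)\approx x$, with all $u_l\in\{x,y\}$, such that
each of the $r$ positions holds $y$ in at least one of the equations. We say
that $\Sigma$ \emph{implies a cube term} if, for some $k$, every algebra that
satisfies $\Sigma$ has a $k$-cube term. A \emph{Maltsev term} is a term $p$
with $p(x,y,y)\approx p(y,y,x)\approx x$. It is a 2-cube term, and hence so is
a minority term. A \emph{minority-majority term}~\cite{KOVZ} is a term $t$ with
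\[
  t(y,x,x,z,y,y)\approx t(x,y,x,y,z,y)\approx t(x,x,y,y,y,z)\approx y.
\]
Setting $z=x$ and exchanging the names $x$ and $y$ shows that it is a 3-cube
term.

We write $\Sg(X)$ for the subuniverse generated by $X$. It is convenient to let
the factors vary in the subpower membership problem.

\begin{definition}
  Let $\smp$ be the following decision problem:
  \begin{itemize}
    \item INPUT: Similar finite algebras $\m A_1,\dots,\m A_n$, a non-empty set
      $X\subseteq \prod_j A_j$, and a tuple $b\in\prod_j A_j$.
    \item QUESTION: Is $b\in \Sg(X)$?
  \end{itemize}
\end{definition}

For $I\subseteq[n]=\{1,\dots,n\}$, the projections of a tuple $u$ and of a set
of tuples $R$ onto $I$ are denoted by $u_I$ and $R_I$. Two tuples \emph{agree
below $i$} if they have the same projection onto $[i-1]$. A family of maps
$g=(g_1,\dots,g_n)$ is applied to tuples coordinatewise. Every polynomial of
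$\m B=\Sg(X)$ is induced by such a family, in which $g_j$ is a polynomial of
$\m A_j$, and we store polynomials as the tables of the $g_j$.

\begin{observation}\label{obs:search}
  Fix a number $c$. Given an input of $\smp$, the following can be found in
  polynomial time, or shown not to exist:
  \begin{enumerate}
    \item a member of $\Sg(X)$ with prescribed values in at most $c$
      coordinates;
    \item a unary or binary polynomial of $\Sg(X)$ with at most $c$ prescribed
      table entries.
  \end{enumerate}
\end{observation}

\begin{proof}
  For (1), generate the projection onto the coordinates in question (compare
  \cite[Proposition~6.1]{FV}) and keep one full tuple for each element found.
  The tables of the $r$-ary polynomials form the subuniverse of $\prod_j \m
  A_j^{A_j^r}$ generated by the projections and the constants from $X$, so (2)
  is a special case of~(1).
\end{proof}

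\section{Forks and generating sets}\label{sec:forks}

The results of this section are variations on those
of~\cite{BD,BIMMVW,IMMVW,KS}. We include proofs because we need versions in
which the algebras are not fixed.

Fix $k\ge 2$ and let $\m A_1,\dots,\m A_n$ have a common $k$-cube term. By
\cite{BIMMVW} and \cite[Theorem~3.5]{KS}, they generate a congruence modular
variety and have a common $(k+3)$-ary \emph{parallelogram term} $P$, that is, a
term satisfying
\begin{align}
  P(x,x,y,\ z,y,\dots,y)&\approx y,\label{eq:par1}\\
  P(y,x,x,\ y,\dots,y,z,y,\dots,y)&\approx y,\label{eq:par2}
\end{align}
where $z$ in (\ref{eq:par2}) may occupy any one of the last $k-1$ positions.
This term is used only in proofs, and our algorithms do not need to know it.

Let $R$ be a subuniverse of $\prod_j\m A_j$. A tuple $b$ is \emph{locally in
$R$} if $b_I\in R_I$ whenever $|I|\le k$. An \emph{obstruction} for $b$ is a
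minimal set $I$ with $b_I\notin R_I$. If $b$ is locally in $R$ and $I$ is an
obstruction, then $|I|>k$, and for each $j\in I$ there is a tuple $w^j\in R_I$
that differs from $b_I$ only in coordinate $j$. When some $i\in I$ has been
singled out, we write tuples indexed by $I$ as $(u,c)$, where $c$ is the $i$-th
entry, and we put $b_I=(b',b_i)$.

\begin{lemma}\label{lem:par}
  Let $b$ be locally in $R$, let $I$ be an obstruction, and let $i\in I$. If a
  subuniverse $R^*\supseteq R_I$ of $\prod_{j\in I}\m A_j$ contains $(b',c)$,
  $(u,c)$, and $(u,b_i)$ for some $u$ and $c$, then it contains $b_I$.
\end{lemma}

\begin{proof}
  Choose distinct $j_2,\dots,j_k\in I\setminus\{i\}$. Then
  \[
    P\bigl((b',c),(u,c),(u,b_i),w^i,w^{j_2},\dots,w^{j_k}\bigr)=b_I,
  \]
  by (\ref{eq:par1}) in coordinate $i$ and by (\ref{eq:par2}) in the other
  coordinates.
\end{proof}

An \emph{$i$-fork} of $R$ is a pair $(u_i,v_i)$, where $u,v\in R$ agree below
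$i$. If $R$ is subdirect, then the $i$-forks form a reflexive and symmetric
subuniverse of $\m A_i^2$. Its transitive closure is therefore a congruence of
$\m A_i$, which we denote by $\theta_i(R)$.

\begin{lemma}\label{lem:fork}
  Let $R$ be subdirect and let $b$ be locally in $R$. If some $w\in R$ agrees
  with $b$ below $i$ and $(w_i,b_i)\in\theta_i(R)$, then $b_{[i]}\in R_{[i]}$.
\end{lemma}

\begin{proof}
  Otherwise there is an obstruction $I\subseteq[i]$, and $i\in I$ because of
  $w$. Let $R^*$ be maximal among the subuniverses that contain $R_I$ and omit
  $b_I$. Put
  \begin{align*}
    T&=\{(c,c') : (u,c),(u,c')\in R^* \text{ for some $u$}\},\\
    R^+&=\{(v,c') : (v,c)\in R^* \text{ and } (c,c')\in T \text{ for some $c$}\}.
  \end{align*}
  Then $R^+$ is a subuniverse that contains $R^*$, and it omits $b_I$ by
  Lemma~\ref{lem:par}. Hence $R^+=R^*$, which means that we stay in $R^*$ when
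  we change the $i$-th entry of a tuple along $T$. But $T$ contains all
  $i$-forks of $R$, so a sequence of such changes takes $w_I$ to $b_I$. This is
  a contradiction.
\end{proof}

\begin{lemma}\label{lem:gen}
  A subset $S$ of $R$ generates $R$ if it has the following properties:
  \begin{enumerate}
    \item $S_I=R_I$ whenever $|I|\le k$;
    \item for each $i$ and each $a\in R_{\{i\}}$ there is $v\in S$ with $v_i=a$
      such that every tuple $(v_1,\dots,v_{i-1},c)$ in $R_{[i]}$ is in
      $S_{[i]}$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Let $R'=\Sg(S)$ and suppose that $b\in R\setminus R'$. By (1), $b$ is locally
  in $R'$. Take the least $i$ with $b_{[i]}\notin R'_{[i]}$, a tuple $w\in R'$
  that agrees with $b$ below $i$, and an obstruction $I\subseteq[i]$ with
  respect to $R'$. Then $i\in I$.

  The term $p(x,y,z)=P(x,y,z,x,\dots,x)$ satisfies $p(x,y,y)\approx x$. Let $v$
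  be given by (2) for $a=b_i$. The tuple $p(v,b,w)\in R$ agrees with $v$ below
  $i$, and its $i$-th entry is $c=p(b_i,b_i,w_i)$. So by (2), $R'_I$ contains
  both $(u,c)$ and $(u,b_i)$, where $u=v_{I\setminus\{i\}}$. Now choose
  distinct $j_1,\dots,j_k\in I\setminus\{i\}$. Then $R'_I$ also contains
  \[
    P\bigl(w^{j_1},w^{j_1},w_I,w^{j_1},w^{j_2},\dots,w^{j_k}\bigr)=(b',c).
  \]
  Here we used the definition of $c$ in coordinate $i$, equation
  (\ref{eq:par1}) in coordinate $j_1$, and (\ref{eq:par2}) elsewhere.
  Lemma~\ref{lem:par} gives $b_I\in R'_I$, a contradiction.
\end{proof}

A \emph{constraint} consists of indices $j_1,\dots,j_r$ and a set $Y\subseteq
A_{j_1}\times\dots\times A_{j_r}$. A tuple $x\in\prod_jA_j$ satisfies it if
$(x_{j_1},\dots,x_{j_r})\in\Sg(Y)$.

\begin{proposition}\label{prop:csp}
  Fix $k$. Given algebras $\m A_1,\dots,\m A_n$ with a common $k$-cube term and
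  a list of constraints, a generating set for the subuniverse of all tuples
  that satisfy the constraints can be computed in polynomial time, using an
  oracle for $\smp$ on products of copies of the $\m A_j$.
\end{proposition}

\begin{proof}
  To \emph{query} a subuniverse $R$ is to decide if a given partial tuple
  extends to a member of $R$. With polynomially many queries we can find such
  an extension, one coordinate at a time, and hence we can build a set $S$ as
  in Lemma~\ref{lem:gen}. The size of $S$ is bounded by a fixed polynomial in
  the number and the sizes of the factors.

  Conversely, if we have generators of $R$, then the oracle lets us query $R$.
  For two coordinates $s$ and $t$ that carry the same algebra, it also lets us
  query $\{x\in R: x_s=x_t\}$, by trying all common values of $x_s$ and $x_t$.

  Start with the direct product of $\prod_j\m A_j$ and of the subuniverses
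  $\Sg(Y)$, one for each constraint. It can be queried factor by factor. Impose
  one at a time the equalities that identify the coordinates of each $\Sg(Y)$
  with the corresponding $j_1,\dots,j_r$, and compute a new set $S$ after each
  step. Finally, project onto $\prod_jA_j$. The bound on $|S|$ is the same at
  every step, so the total time is polynomial.
\end{proof}

\section{Computing in products of quasigroups}\label{sec:quasi}

A finite \emph{quasigroup} is a finite set with a multiplication for which all
of the maps $L_y\colon x\mapsto y\cdot x$ and $x\mapsto x\cdot y$ are
permutations. The inverses of these maps are powers of them, so the two
divisions are term operations. It follows that finitely many finite quasigroups
have a common Maltsev term, namely $(x/(y\backslash y))\cdot(y\backslash z)$.
Also, a proper subquasigroup $K$ has at most half of the elements, since
$K\cdot v$ is disjoint from $K$ when $v\notin K$.

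We will use two standard consequences of Sims' method~\cite{FHL,Seress}. For a
permutation group given by generators, one can decide in polynomial time if it
contains a given permutation, and if one of its members maps a given tuple of
points to another given tuple.

\begin{proposition}\label{prop:quasi}
  The restriction of $\smp$ to products of quasigroups is in \compP.
\end{proposition}

\begin{proof}
  Let $X\subseteq Q=\prod_jQ_j$, let $K=\Sg(X)$, and fix $o\in X$. The group
  $H=\prod_j\Sym(Q_j)$ acts faithfully on the disjoint union of the $Q_j$. It
  also acts on $Q$, and it contains $L_y$ for each $y\in Q$. Define subgroups
  of $H$ by
  \[
    \Gamma_0=\langle L_{x/o}: x\in X\rangle,\qquad
    \Gamma_{t+1}=\langle \Gamma_t\cup\{L_y : y\in \Gamma_t o\}\rangle.
  \]
  By induction every $\Gamma_t$ preserves $K$, and so the orbit $\Gamma_to$
  lies between $X$ and $K$. For some $t\le\log_2|H|$ we have
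  $\Gamma_{t+1}=\Gamma_t$. Then $\Gamma_to$ is closed under multiplication, so
  it equals $K$, and we can test in polynomial time if $b\in\Gamma_to$.

  It remains to compute generators of $\Gamma_{t+1}$ without listing the orbit.
  Let $W$ be the group, under pointwise multiplication, of all families
  $\psi=(\psi_1,\dots,\psi_n)$ of maps $\psi_j\colon Q_j\to\Sym(Q_j)$. It acts
  faithfully on the disjoint union of the sets $Q_j^2$, by
  $(a,c)\mapsto(a,\psi_j(a)(c))$. For $g\in H$, the map $\psi\mapsto\psi\circ
  g$ is an automorphism of $W$. Let $\lambda\in W$ be the family with
  $\lambda(y)=L_y$ for all $y\in Q$, and let
  \[
    \Delta=\langle \lambda\circ g : g\in\Gamma_t\rangle\le W.
  \]
  This is the least subgroup that contains $\lambda$ and is closed under
  $\psi\mapsto\psi\circ g$ for each generator $g$ of $\Gamma_t$. To compute it,
  start with the list $(\lambda)$, and append $\psi\circ g$ whenever $\psi$ is
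  on the list, $g$ is a generator of $\Gamma_t$, and $\psi\circ g$ is outside
  the group that the list generates. This happens at most $\log_2|W|$ times.

  The evaluation $\psi\mapsto\psi(o)$ is a homomorphism from $W$ to $H$, and it
  maps $\Delta$ onto $\langle L_{g(o)}: g\in\Gamma_t\rangle$. So we obtain
  generators of $\Gamma_{t+1}$ by adding the values at $o$ of the listed
  families to the generators of $\Gamma_t$.
\end{proof}

In the next proposition the algebras $\m A_j$ are arbitrary, and the maps
$\varphi_j$ need not respect any structure. The proof is an analogue of the
linear-algebraic equivalence test for weighted tree automata~\cite{Seidl}, with
a quasigroup of maps in place of a vector space of linear forms.

\begin{proposition}\label{prop:image}
  Given similar algebras $\m A_1,\dots,\m A_n$, a non-empty set
  $X\subseteq\prod_jA_j$, quasigroups $Q_1,\dots,Q_n$, and maps
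  $\varphi_j\colon A_j\to Q_j$, one can compute in polynomial time generators
  of the subquasigroup of $\prod_jQ_j$ generated by $\varphi(\Sg(X))$.
\end{proposition}

\begin{proof}
  Let $B=\Sg(X)$. We first reduce to the case in which all basic operations are
  binary. Let $r$ be the largest arity, and replace $A_j$ by the set of
  non-empty words over $A_j$ of length at most $r$. One new operation
  concatenates two words and keeps at most the first $r$ letters. For each old
  $s$-ary operation $f$ there is a new operation, with a dummy second variable,
  that sends a word $a_1\dots a_s$ to the letter $f(a_1,\dots,a_s)$ and fixes
  words of other lengths. Let $\varphi_j$ act on the first letter of a word.
  The new tables have polynomial size. The new subuniverse generated by $X$
  contains $B$ and consists of coordinatewise concatenations of members of $B$,
  so its image under $\varphi$ is still $\varphi(B)$.

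  It is enough to solve the following task: given generators of a non-empty
  subquasigroup $K$ of $\prod_jQ_j$, find $s\in B$ with $\varphi(s)\notin K$ or
  report that there is none. Indeed, we can start with the subquasigroup
  generated by $\varphi(X)$ and keep adding such elements $\varphi(s)$. Each of
  them at least doubles $|K|$.

  For $S\subseteq B$, put
  \begin{align*}
    N(S)&=\Bigl\{\psi\in\prod\nolimits_jQ_j^{A_j} : \psi(s)\in K
      \text{ for all } s\in S\Bigr\},\\
    \overline S&=\Bigl\{w\in\prod\nolimits_jA_j : \psi(w)\in K
      \text{ for all } \psi\in N(S)\Bigr\}.
  \end{align*}
  The set $N(S)$ is a subquasigroup of a product with $\sum_j|A_j|$ factors. It
  contains the constant maps into $K$, and it is defined by $|S|$ constraints.
  By Propositions~\ref{prop:csp} and~\ref{prop:quasi} we can compute generators
  of $N(S)$ in polynomial time. Since $\psi\mapsto\psi(w)$ is a homomorphism of
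  quasigroups, we can then decide if $w\in\overline S$ by testing if
  $\psi(w)\in K$ for each generator $\psi$.

  Start with $S=X$. As long as there are a basic operation $f$ and $s,s'\in S$
  with $f(s,s')\notin\overline S$, add $f(s,s')$ to $S$. Each addition replaces
  $N(S)$ by a proper subquasigroup, so there are at most
  $\sum_j|A_j|\log_2|Q_j|$ of them.

  \begin{claim}
    When this process stops, $B\subseteq\overline S$.
  \end{claim}

  \begin{proof}
    Suppose that a family $g$ of maps $g_j\colon A_j\to A_j$ sends $S$ into
    $\overline S$. Then $\psi\circ g\in N(S)$ for every $\psi\in N(S)$, and so
    $g$ sends $\overline S$ into $\overline S$. Let $f$ be a basic operation.
    Taking $g(x)=f(s,x)$ with $s\in S$ gives $f(S,\overline S)\subseteq
    \overline S$. We may therefore take $g(x)=f(x,w)$ with $w\in\overline S$,
    which gives $f(\overline S,\overline S)\subseteq\overline S$. Thus
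    $\overline S$ is a subuniverse, and it contains $X$.
  \end{proof}

  Finally, test if $\varphi(s)\in K$ for each $s\in S$. If one of the tests
  fails, we have the element we were looking for. Otherwise $\varphi\in N(S)$,
  and the claim gives $\varphi(B)\subseteq K$.
\end{proof}

\section{Local quasigroups}\label{sec:local}

In this section $\m B=\Sg(X)$ is a subdirect product of algebras $\m
A_1,\dots,\m A_n$ with a common cube term, $i\in[n]$, and $\mu$ is a minimal
non-zero congruence of $\m A_i$. Let $\alpha$ and $\beta$ be the preimages of
the equality relation and of $\mu$ under the $i$-th projection. These are
congruences of $\m B$, and $\beta$ covers $\alpha$.

Call a unary polynomial $g$ of $\m B$ \emph{separating} if $(g(u),g(v))\notin
\alpha$ for some $(u,v)\in\beta$. A \emph{minimal set} is a set that is minimal
under inclusion among the images of separating polynomials. We need the
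following facts about a minimal set $U$.
\begin{itemize}
  \item[(T1)] $U$ is the image of a unary polynomial $e$ with $e\circ e=e$. For
    every $(u,v)\in\beta\setminus\alpha$ there is a unary polynomial $g$ with
    $g(B)=U$ and $(g(u),g(v))\notin\alpha$ \cite[Theorems~2.8 and~2.11]{HM}.
  \item[(T2)] Either $|U|=2$, or all of the following hold:
    \begin{itemize}
      \item[(a)] $\beta$ is abelian over $\alpha$;
      \item[(b)] for every $o\in U$ there is $a\in U$ with
        $(o,a)\in\beta\setminus\alpha$;
      \item[(c)] some ternary polynomial $d$ of $\m B$ restricts to a Maltsev
        operation on $U$ that is a permutation of $U$ in each variable when the
        other two are fixed in $U$.
    \end{itemize}
\end{itemize}
For (T2), recall that in a congruence modular variety the type of
$\langle\alpha,\beta\rangle$ is $\mathbf 2$, $\mathbf 3$, or $\mathbf 4$, and
$U$ has empty tail \cite[Theorem~8.5]{HM}. In the last two types $|U|=2$
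\cite[Lemma~4.17]{HM}. In type $\mathbf 2$, (b) restates that the tail is
empty, and (a) and (c) are \cite[Theorem~5.7 and Lemma~4.20]{HM}.

Let $h$ be a unary polynomial with $h(U)\subseteq U$. If $h$ sends some
$\beta$-related pair from $U$ to a pair outside $\alpha$, then $h\circ e$ is
separating, and so $h$ permutes $U$ by minimality. Conversely, if $h$ permutes
$U$, then a power of $h$ inverts it on $U$, and so $h$ sends no pair from
$U^2\setminus\alpha$ into $\alpha$. We use both remarks in the proof of the
next lemma, which is a case of the well-known twin lemma (see~\cite{Kiss}).

\begin{lemma}\label{lem:twin}
  Let $U$ be a minimal set with $|U|>2$ and let $f$ be a binary polynomial with
  $f(U,U)\subseteq U$. If $x\mapsto f(x,o)$ permutes $U$ for some $o\in U$,
  then $x\mapsto f(x,v)$ permutes $U$ for every $v\in U$.
\end{lemma}

\begin{proof}
  Write $\equiv$ for $\alpha$, and pick $a\in U$ with
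  $(o,a)\in\beta\setminus\alpha$. Suppose that $x\mapsto f(x,v)$ does not
  permute $U$. Then $v\ne o$ and $f(a,v)\equiv f(o,v)$. The polynomial
  \[
    q(x,y)=d\bigl(d(f(x,y),f(o,y),f(o,o)),\,f(x,o),\,o\bigr)
  \]
  satisfies $q(x,o)=q(o,y)=o$ for all $x,y\in U$. Since $x\mapsto
  d(f(o,o),f(x,o),o)$ permutes $U$ and fixes $o$, we have
  \[
    q(a,v)\equiv d(f(o,o),f(a,o),o)\not\equiv o=q(o,v).
  \]
  So $x\mapsto q(x,v)$ permutes $U$. Let $\pi$ be a polynomial that inverts it
  on $U$. Then $\pi(o)=o$ and $(\pi(a),o)\in\beta$. As $\beta$ is abelian over
  $\alpha$, the equality $q(o,a)=q(o,o)$ implies that $q(\pi(a),a)\equiv
  q(\pi(a),o)=o$.

  Now let $h(z)=d(z,q(\pi(z),z),o)$. We have $h(o)=o$ and $h(a)\equiv a$, so
  $h$ permutes $U$. But $h(v)=d(v,v,o)=o=h(o)$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:minimal}
  Given $\m A_1,\dots,\m A_n$, $X$, $i$, and $\mu$ as above, one can compute in
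  polynomial time a unary polynomial $e=e\circ e$ of $\m B$ whose image $U$ is
  a minimal set. Membership in $U$ can also be decided in polynomial time.
\end{proposition}

\begin{proof}
  We maintain a separating polynomial $e=e\circ e$, starting with the identity.
  Write $U=e(B)$ and $U_j=e_j(A_j)$, so that $U_j$ is the $j$-th projection of
  $U$. Using Observation~\ref{obs:search}, search for distinct $\mu$-related
  $a,a'\in U_i$, an index $j$, distinct $s,s'\in U_j$, and a unary polynomial
  $h$ with
  \[
    h_i(a)=a,\qquad h_i(a')=a',\qquad h_j(s)=h_j(s').
  \]
  If the search succeeds, replace $e$ by the power of $e\circ h\circ e$ that is
  equal to its own square. This power is easy to compute in each coordinate
  separately. Its $i$-th component fixes $a$ and $a'$, so it is separating.
  None of the sets $U_l$ grows and $U_j$ shrinks, so the search fails after at
  most $\sum_l|A_l|$ rounds.

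  At that point $U$ is a minimal set. If not, then $U$ properly contains a
  minimal set $V$, and by (T1) $V=h(B)$ for a polynomial $h=h\circ h$. The set
  $V$ contains a pair from $\beta\setminus\alpha$, and we can take its $i$-th
  entries as $a$ and $a'$. For $u\in U\setminus V$, the members $u$ and $h(u)$
  of $U$ differ in some coordinate $j$, and we can take their $j$-th entries as
  $s$ and $s'$. So the search would have succeeded.

  To decide membership in $U$, choose distinct $\mu$-related $a,a'\in U_i$.
  Find members of $B$ with $i$-th entries $a$ and $a'$, and apply $e$ to them
  to get $o,o'\in U$ with the same $i$-th entries. Then search for a binary
  polynomial $f$ with
  \[
    f_i(a,a)=a,\qquad f_i(a,a')=f_i(a',a)=a'.
  \]
  If one is found, define a multiplication on each $U_j$ by $x\cdot
  y=e_j(f_j(x,y))$. Note that $U$ is closed under the coordinatewise
  multiplication.

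  Suppose first that $f$ is found and every $U_j$ is a quasigroup. Then
  $U=e(B)$ is a subquasigroup of $\prod_jU_j$. Proposition~\ref{prop:image}
  with $\varphi=e$ gives generators of $U$, and Proposition~\ref{prop:quasi}
  decides membership.

  In the remaining case we claim that $U=\{o,o'\}$, so that membership is
  trivial. Indeed, suppose that $|U|>2$. Then the search succeeds, since
  $d(x,o,y)$ has the required values. Whichever $f$ is found, the polynomials
  $x\mapsto x\cdot o$ and $x\mapsto o\cdot x$ send $(o,o')$ to a pair outside
  $\alpha$, so they permute $U$. By Lemma~\ref{lem:twin}, applied to each of
  the two variables, $U$ is a quasigroup. Hence so are its homomorphic images
  $U_j$, and we are in the first case.
\end{proof}

\section{Subpower membership with a cube term is in \compP}\label{sec:smp}

We can now put the pieces together. In the following theorem the cube term is
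only promised to exist, and it does not have to be supplied with the input.

\begin{theorem}\label{thm:smp}
  For each $k\ge2$ there is a polynomial-time algorithm that solves $\smp$ on
  all inputs in which $\m A_1,\dots,\m A_n$ have a common $k$-cube term.
\end{theorem}

\begin{proof}
  The algorithm has three steps.

  Step 1: Refining the coordinates. Replace each $\m A_j$ by the subalgebra
  generated by the $j$-th entries of the members of $X$, and reject if $b_j$ is
  not in it. Compute a maximal chain of congruences
  \[
    0=\gamma_0<\gamma_1<\dots<\gamma_r=1
  \]
  of $\m A_j$, by repeatedly choosing a minimal non-zero principal congruence
  of the current quotient. Replace coordinate $j$ by the coordinates $\m
  A_j/\gamma_{r-1},\dots,\m A_j/\gamma_0$, in this order. This embeds the old
  product into the new one, so the answer does not change. If no coordinates
  are left, accept.

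  We keep the notation $\m A_1,\dots,\m A_n$, $X$, $b$ for the new input, and
  we let $B=\Sg(X)$, which is subdirect. If the new $\m A_i$ is a quotient by
  $\gamma_t$, let $\mu_i=\gamma_{t+1}/\gamma_t$. This is a minimal non-zero
  congruence of $\m A_i$, and by construction
  \begin{equation}\label{eq:refined}
    \text{if $u,v\in B\cup\{b\}$ agree below $i$, then $(u_i,v_i)\in\mu_i$.}
  \end{equation}

  Step 2: Small projections. Reject if $b$ is not locally in $B$. This can be
  checked by Observation~\ref{obs:search}.

  Step 3: Minimal sets. For each $i$, apply Proposition~\ref{prop:minimal} to
  $\mu_i$ to get a polynomial $e$ and a minimal set $U=e(B)$. For each pair of
  distinct $\mu_i$-related elements $a$ and $a'$, find a unary polynomial $h$
  such that $g=e\circ h$ satisfies $g_i(a)\ne g_i(a')$. It exists by (T1), and
  it can be found by Observation~\ref{obs:search}. Reject if $g(b)\notin U$. If
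  no test has led to rejection, accept.

  All three steps take polynomial time, and every $b\in B$ is accepted. Suppose
  that some $b\notin B$ is accepted. Let $i$ be least with $b_{[i]}\notin
  B_{[i]}$, and let $w\in B$ agree with $b$ below $i$. By (\ref{eq:refined}),
  $w_i$ and $b_i$ are distinct and $\mu_i$-related. Let $g$ be the polynomial
  that Step~3 used for this pair. Then $g(b)\in B$ because the test was passed,
  and $g(w)\in B$ because $g$ is a polynomial. These two tuples agree below $i$
  and differ at $i$, so $\theta_i(B)$ is non-zero.

  By (\ref{eq:refined}) we have $\theta_i(B)\le\mu_i$, and hence
  $\theta_i(B)=\mu_i$. In particular $(w_i,b_i)\in\theta_i(B)$. Since $b$ is
  locally in $B$, Lemma~\ref{lem:fork} gives $b_{[i]}\in B_{[i]}$, a
  contradiction.
\end{proof}

The algebras with a cube term are exactly those with few
subpowers~\cite{BIMMVW}, so this answers the question from~\cite{IMMVW}.

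\begin{corollary}
  Every finite algebra with finitely many basic operations and few subpowers,
  and in particular every such algebra with a Maltsev term, has its subpower
  membership problem in \compP. The uniform problem $\smp^{\mathrm{Un}}$
  of~\cite{KOVZ}, in which an algebra with a basic Maltsev operation is part of
  the input, is also in \compP.
\end{corollary}

\section{Deciding minority in idempotent algebras is \compP-complete}

Since~\cite{KOVZ} reduces $\minority$ to $\smp^{\mathrm{Un}}$ in polynomial
time, we already know that $\minority$ is in \compP. With
Proposition~\ref{prop:csp} we can treat a much larger class of conditions, and
the upper bound is matched by a lower bound.

\begin{theorem}\label{thm:main}
  Let $\Sigma$ be a strong linear Maltsev condition that implies a cube term.
  Then $\satid(\Sigma)$ is in \compP, and tables of term operations that
  witness $\Sigma$ can be found in polynomial time when they exist. If $\Sigma$
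  is consistent, then $\satid(\Sigma)$ is \compP-complete under logarithmic
  space reductions.
\end{theorem}

\begin{proof}
  Suppose that $\Sigma$ implies a $k$-cube term. We may assume that it does not
  equate two distinct variables. Having a $k$-cube term is equivalent to having
  a $k$-edge term~\cite{BIMMVW}, and Horowitz~\cite{Horowitz} showed that for
  fixed $k$ this can be tested in polynomial time in idempotent algebras. We
  run this test on the input $\m A$ and reject if it fails.

  Otherwise, for each $r$-ary symbol $f$ of $\Sigma$ we introduce $|A|^r$
  unknowns with values in $\m A$, which stand for the entries of the table of
  $f$. One constraint says that this table is in the subuniverse of $\m
  A^{A^r}$ generated by the projections. Under each assignment of values to its
  variables, an equation of $\Sigma$ says that two unknowns are equal or that
  an unknown has a given value. These are constraints too, because the equality
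  relation and, by idempotence, all singletons are subuniverses. We get
  polynomially many constraints, and their solutions are exactly the witnesses
  for $\Sigma$. Proposition~\ref{prop:csp} and Theorem~\ref{thm:smp} now give
  the upper bound.

  For the lower bound we use the following \compP-complete problem~\cite{JL}:
  given a finite groupoid $(G,\circ)$, a non-empty $X\subseteq G$, and $b\in
  G$, decide if $b\in\Sg(X)$. Fix idempotent operations that satisfy $\Sigma$
  on a finite set $D$ with $|D|\ge2$, and let $r\ge2$ bound their arities. Let
  $A$ be the least power of $D$ with $|A|>|G|$. For each symbol $f$ of
  $\Sigma$, let $f^*$ be the corresponding coordinatewise operation on $A$.
  Regard $G$ as a subset of $A$, and fix $0\in A\setminus G$ and $g_0\in X$.

  The basic operations of $\m A$ are idempotent, and on non-constant tuples
  they are given by
  \begin{align*}
    c_g(x_1,\dots,x_r)&=g \qquad\text{for each $g\in X$,}\\
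    h(x_1,\dots,x_r,u,v)&=
      \begin{cases}u\circ v&\text{if $u,v\in G$,}\\ g_0&\text{otherwise,}\end{cases}\\
    \hat f(x_1,\dots,x_s,u)&=
      \begin{cases}f^*(x_1,\dots,x_s)&\text{if $u=b$,}\\ g_0&\text{otherwise,}\end{cases}
  \end{align*}
  where $f$ ranges over the symbols of $\Sigma$ and $s$ is the arity of $f$.
  These tables can be produced in logarithmic space.

  If $b\in\Sg(X)$, then the $c_g$ and $h$ compose to an $r$-ary term $T$ that
  has value $b$ on all non-constant tuples. Then $\hat
  f(x_1,\dots,x_s,T(x_1,\dots,x_s,\dots,x_s))$ is the operation $f^*$, so $\m
  A$ satisfies $\Sigma$. If $b\notin\Sg(X)$, then $\Sg(X)\cup\{0\}$ is a
  subuniverse of $\m A$. On it, a term has value $0$ only if all variables that
  occur in the term have value $0$. Substituting $x=0$ and $y=g_0$ into the
  cube equations shows that $\m A$ has no cube term, and so it does not satisfy
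  $\Sigma$.
\end{proof}

The operation $x+y+z$ of $\mathbb Z_2$ shows that both of the conditions
from~\cite{KOVZ} are consistent.

\begin{corollary}
  The problem $\minority$ is \compP-complete, and so is the problem of deciding
  if a finite idempotent algebra has a minority-majority term.
\end{corollary}

\section{Idempotence and the cube term are both needed}

Kozik~\cite{Kozik} constructed a finite algebra $\m G$ for which it is
\compEXPTIME-complete to decide, given a non-empty $X\subseteq G^n$ and $b\in
G^n$, if $b\in\Sg(X)$. Both theorems of this section are proved by reductions
from this problem, and we write $B=\Sg(X)$ throughout. The idea of encoding a
membership problem with the help of an added absorbing element comes
from~\cite{FV,Horowitz}.

\begin{theorem}\label{thm:general}
  If $\Sigma$ is a consistent strong Maltsev condition that implies a cube
  term, then $\sat(\Sigma)$ is \compEXPTIME-complete. In particular, it is
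  \compEXPTIME-complete to decide if a finite algebra has a minority term, a
  Maltsev term, or a majority term.
\end{theorem}

\begin{proof}
  Let $D$ be as in the previous proof. By repeating a coordinate we may assume
  that $n$ is a power of $|D|$. Fix a set $E\supsetneq G$ whose size is a power
  of $|D|$, and fix $\bot\in E\setminus G$. Extend the operations of $\m G$ to
  $E$ by giving them the value $\bot$ whenever an argument is outside $G$.
  Identifying $[n]$ and $E$ with powers of $D$, we get idempotent operations
  $f^*$ on $A=[n]\times E$ that satisfy $\Sigma$ and preserve each set
  $A_j=\{j\}\times E$.

  The algebra $\m A$ has the following basic operations, one for each $x\in X$,
  each basic operation $g$ of $\m G$, and each symbol $f$ of $\Sigma$. In every
  case $j$ denotes the first component of $a_1$, and $a_l'$ denotes the second
  component of $a_l$:
  \begin{align*}
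    c_x(a_1)&=(j,x_j),\\
    \hat g(a_1,\dots,a_s)&=(j,g(a'_1,\dots,a'_s)),\\
    \hat f(a_1,\dots,a_s,u)&=
      \begin{cases}f^*(a_1,\dots,a_s)&\text{if $u=(j,b_j)$,}\\
      (j,\bot)&\text{otherwise.}\end{cases}
  \end{align*}
  The arities are bounded, so $\m A$ can be built in polynomial time.

  If $b\in B$, then the $c_x$ and $\hat g$ compose to a unary term $T$ that has
  value $(j,b_j)$ on all of $A_j$, for each $j$. Then $\hat
  f(x_1,\dots,x_s,T(x_1))$ is the operation $f^*$, so $\m A$ satisfies
  $\Sigma$.

  Suppose that $b\notin B$. Each $A_j$ is a subuniverse of $\m A$. We identify
  their product with $E^n$ and let $Z=E^n\setminus G^n$. On $B\cup Z$, each
  $c_x$ takes values in $B$. Each $\hat f$ takes values in $Z$, because its
  last argument differs from $b$. Each $\hat g$ takes a value in $B$ if all of
  its arguments are in $B$, and a value in $Z$ otherwise. So $B\cup Z$ is a
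  subuniverse, and sending $B$ to $1$ and $Z$ to $0$ maps it homomorphically
  onto a two-element algebra whose operations are constants and conjunctions.
  This algebra has no cube term, so $\m A$ has none either.
\end{proof}

A ternary operation is \emph{totally symmetric} if its value depends only on
the set of its arguments. Having such a term is the strong linear Maltsev
condition
\[
  t(x,y,z)\approx t(y,x,z)\approx t(y,z,x),\qquad t(x,x,y)\approx t(x,y,y).
\]

\begin{theorem}\label{thm:ts}
  Deciding if a finite idempotent algebra has a ternary totally symmetric term
  is \compEXPTIME-complete. In particular, this problem is not in \compP.
\end{theorem}

\begin{proof}
  On $S=\{-1,0,1\}$ define
  \[
    \midr(s_1,s_2,s_3)=\sgn\bigl(\max\nolimits_l s_l+\min\nolimits_l s_l\bigr).
  \]
  This operation is idempotent, totally symmetric, monotone, and odd. Its value
  is $0$ exactly when all arguments are $0$ or both signs occur among them.
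  Extend $\m G$ by an absorbing element $\bot$, and let
  \[
    A=[n]\times S\times S\times(G\cup\{\bot\}).
  \]
  We denote the components of $a\in A$ by $\ell(a)$, $\delta(a)$,
  $\varepsilon(a)$, and $\gamma(a)$.

  For a triple $\bar a=(a_1,a_2,a_3)$, let $\ell$ be the least of the
  $\ell(a_l)$, let $\delta$ and $\varepsilon$ be the results of applying
  $\midr$ to the $\delta(a_l)$ and to the $\varepsilon(a_l)$, and let
  $\sigma=\sgn\sum_l\delta(a_l)$. Let $\gamma$ be the common value of the
  $\gamma(a_l)$ if they are equal, and $\bot$ if they are not. Call $\bar a$
  \emph{level} if the three $\delta(a_l)$ are equal. The operation
  \[
    \tau(\bar a)=
    \begin{cases}
      (\ell,\delta,\varepsilon,\gamma)&\text{if $\bar a$ is level,}\\
      (\ell,\delta,0,\gamma)&\text{otherwise}
    \end{cases}
  \]
  is idempotent and totally symmetric.

  Each basic operation of $\m A$ has a triple $\bar a$ as its first three
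  arguments and returns $\tau(\bar a)$ if $\bar a$ is level. Thus $\m A$ is
  idempotent. If $\bar a$ is not level, the values are
  \begin{align*}
    c_x(\bar a)&=(\ell,\delta,\sigma,x_\ell),\\
    \hat g(\bar a,u_1,\dots,u_s)&=
      (\ell,\delta,\sigma,g(\gamma(u_1),\dots,\gamma(u_s))),\\
    m(\bar a,u)&=
      \begin{cases}
        (\ell,\delta,0,\gamma)&\text{if $\gamma(u)=b_\ell$,}\\
        (\ell,\delta,\sigma,\gamma)&\text{otherwise,}
      \end{cases}
  \end{align*}
  where $x$ ranges over $X$ and $g$ over the basic operations of $\m G$. Again
  $\m A$ can be built in polynomial time.

  If $b\in B$, then the $c_x$ and $\hat g$ compose to a ternary term $T$ with
  $\gamma(T(\bar a))=b_\ell$ for all $\bar a$ that are not level. Then $m(\bar
  a,T(\bar a))=\tau(\bar a)$ for all $\bar a$, so $\m A$ has a totally
  symmetric term.

  From now on suppose that $b\notin B$. Let $p_j=(j,1,0,\bot)$ and
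  $q_j=(j,-1,0,\bot)$. For a ternary term $T$, put
  \[
    T^j_1=T(p_j,q_j,q_j),\qquad T^j_2=T(q_j,p_j,q_j),\qquad
    T^j_3=T(q_j,q_j,p_j).
  \]
  These elements have first component $j$. Every basic operation acts on second
  components as $\midr$ of its first three arguments. Hence $\delta(T^j_t)$
  does not depend on $j$, and we denote it by $\delta_t(T)$. Let
  $\Delta(T)=(\delta_1(T),\delta_2(T),\delta_3(T))$.

  \begin{claim}
    Every ternary term $T$ has the following properties.
    \begin{enumerate}
      \item $\delta_s(T)+\delta_t(T)\le0$ whenever $s\ne t$.
      \item The tuple $(\gamma(T^j_1))_{j\in[n]}$ lies in $B$ or has an entry
        $\bot$. In particular, it is not $b$.
      \item If $\Delta(T)=(0,0,0)$, then $\varepsilon(T^j_1)\le0$ for all $j$,
        and $\varepsilon(T^j_1)=-1$ for some $j$.
    \end{enumerate}
  \end{claim}

  \begin{proof}
    The claim holds for variables. Let $T=F(U,V,W,\dots)$, where $F$ is a basic
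    operation and the claim holds for its arguments. Property (1) is inherited
    because $\midr$ is monotone and odd.

    Whether the triple $(U^j_1,V^j_1,W^j_1)$ is level does not depend on $j$.
    So there are three possibilities for the tuple in (2). It is a member of
    $X$, or it is obtained by applying an operation $g$ to the tuples of some
    of the arguments, or its entries are the values $\gamma$ of these triples.
    In the last case it has an entry $\bot$ or equals the tuple of $U$. In each
    case (2) is inherited.

    For (3), let $\Delta(T)=(0,0,0)$. If $\Delta(U)$, $\Delta(V)$, and
    $\Delta(W)$ are all zero, then $\varepsilon(T^j_1)$ is obtained by applying
    $\midr$ to three numbers from $\{-1,0\}$, and it is $-1$ whenever
    $\varepsilon(U^j_1)=-1$. So (3) holds.

    Otherwise, for some $t$ the numbers $\delta_t(U)$, $\delta_t(V)$,
    $\delta_t(W)$ are not all zero, and so one of them is $1$. By (1), the
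    vector with this entry has $-1$ in its other two positions. Since
    $\Delta(T)$ is zero, each of those positions holds $1$ in another of the
    three vectors. By (1) again, $\Delta(U)$, $\Delta(V)$, and $\Delta(W)$ are
    \[
      (1,-1,-1),\qquad(-1,1,-1),\qquad(-1,-1,1)
    \]
    in some order. So the triples $(U^j_1,V^j_1,W^j_1)$ are not level and have
    $\sigma=-1$. It follows that $\varepsilon(T^j_1)=-1$, except when $F=m$ and
    its fourth argument has last component $b_j$, in which case
    $\varepsilon(T^j_1)=0$. By (2) for the fourth argument, this exception
    cannot occur for every $j$.
  \end{proof}

  Changing the signs of the second and third components is an automorphism of
  $\m A$ that exchanges $p_j$ and $q_j$. If $T$ were totally symmetric, this
  automorphism would fix each $T^j_t$. Then $\Delta(T)=(0,0,0)$ and
  $\varepsilon(T^j_1)=0$ for all $j$, contrary to (3). So $\m A$ has no totally
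  symmetric ternary term.

  The last sentence of the theorem follows from the time hierarchy theorem.
\end{proof}

\section{Conclusion}

Theorems~\ref{thm:main} and~\ref{thm:general} determine the complexity of every
consistent strong linear Maltsev condition that implies a cube term, both for
idempotent algebras and for arbitrary ones. The degree of our polynomial time
bound depends on the dimension of the cube term, and we have made no attempt to
optimize it.

For the linear conditions that do not imply a cube term, we have no
classification in the idempotent case. Some of them, such as having a fixed
number of J\'onsson terms, are in \compP~\cite{KV}, while
Theorem~\ref{thm:ts} shows that others are as hard as possible. A natural next
case is that of a ternary symmetric term, for which local testing is known to
fail~\cite{KK}. More generally, we ask the following.

\begin{open-problem*}
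  For which strong linear Maltsev conditions $\Sigma$ is $\satid(\Sigma)$ in
  \compP? Is it \compEXPTIME-complete for all of the others?
\end{open-problem*}

\begin{thebibliography}{99}

\bibitem{Bergman}
C.~Bergman, \emph{Universal Algebra: Fundamentals and Selected Topics}, CRC
Press, 2012.

\bibitem{BIMMVW}
J.~Berman, P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard,
Varieties with few subalgebras of powers, \emph{Trans. Amer. Math. Soc.} 362
(2010), 1445--1473.

\bibitem{BD}
A.~Bulatov and V.~Dalmau, A simple algorithm for Mal'tsev constraints,
\emph{SIAM J. Comput.} 36 (2006), 16--27.

\bibitem{BMS}
A.~Bulatov, P.~Mayr, and \'A.~Szendrei, The subpower membership problem for
finite algebras with cube terms, \emph{Log. Methods Comput. Sci.} 15 (2019);
arXiv:1803.08019.

\bibitem{FKR}
S.~Fioravanti, M.~Kompatscher, and B.~Rossi, Clonoids over vector spaces,
arXiv:2602.04034, 2026.

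\bibitem{FNV}
R.~Freese, J.~B. Nation, and M.~Valeriote, Testing for a semilattice term,
\emph{Order} 36 (2019), 65--76.

\bibitem{FV}
R.~Freese and M.~Valeriote, On the complexity of some Maltsev conditions,
\emph{Internat. J. Algebra Comput.} 19 (2009), 41--77.

\bibitem{FHL}
M.~Furst, J.~Hopcroft, and E.~Luks, Polynomial-time algorithms for permutation
groups, \emph{Proc. 21st FOCS} (1980), 36--41.

\bibitem{HM}
D.~Hobby and R.~McKenzie, \emph{The Structure of Finite Algebras}, Contemp.
Math. 76, Amer. Math. Soc., 1988.

\bibitem{Horowitz}
J.~Horowitz, Computational complexity of various Mal'cev conditions,
\emph{Internat. J. Algebra Comput.} 23 (2013), 1521--1531.

\bibitem{IMMVW}
P.~Idziak, P.~Markovi\'c, R.~McKenzie, M.~Valeriote, and R.~Willard,
Tractability and learnability arising from algebras with few subpowers,
\emph{SIAM J. Comput.} 39 (2010), 3023--3037.

\bibitem{JL}
N.~D. Jones and W.~T. Laaser, Complete problems for deterministic polynomial
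time, \emph{Theoret. Comput. Sci.} 3 (1976), 105--117.

\bibitem{KK}
A.~Kazda and M.~Kompatscher, The local-global property for $G$-invariant terms,
arXiv:2109.02065, 2021.

\bibitem{KOVZ}
A.~Kazda, J.~Opr\v{s}al, M.~Valeriote, and D.~Zhuk, Deciding the existence of
minority terms, \emph{Canad. Math. Bull.} 63 (2020), 577--591;
arXiv:1901.00316.

\bibitem{KV}
A.~Kazda and M.~Valeriote, Deciding some Maltsev conditions in finite
idempotent algebras, \emph{J. Symb. Log.} 85 (2020); arXiv:1704.05928.

\bibitem{KS}
K.~A. Kearnes and \'A.~Szendrei, Clones of algebras with parallelogram terms,
\emph{Internat. J. Algebra Comput.} 22 (2012), 1250005.

\bibitem{Kiss}
E.~W. Kiss, An easy way to minimal algebras, \emph{Internat. J. Algebra
Comput.} 7 (1997), 55--75.

\bibitem{Kompatscher}
M.~Kompatscher, The subpower membership problem of 2-nilpotent algebras,
arXiv:2309.16549, 2023.

\bibitem{Kozik}
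M.~Kozik, A finite set of functions with an EXPTIME-complete composition
problem, \emph{Theoret. Comput. Sci.} 407 (2008), 330--341.

\bibitem{Mayr}
P.~Mayr, The subpower membership problem for Mal'cev algebras, \emph{Internat.
J. Algebra Comput.} 22 (2012), 1250075.

\bibitem{Rooney}
J.~P. Rooney, \emph{On the Complexity of Several Mal'tsev Condition
Satisfaction Problems}, Ph.D. thesis, McMaster University, 2020.

\bibitem{Seidl}
H.~Seidl, Deciding equivalence of finite tree automata, \emph{SIAM J. Comput.}
19 (1990), 424--437.

\bibitem{Seress}
\'A.~Seress, \emph{Permutation Group Algorithms}, Cambridge University Press,
2003.

\bibitem{Wynne}
P.~Wynne, Structure and complexity of 2-nilpotent Mal'cev algebras,
arXiv:2608.18917, 2026.

\end{thebibliography}

\end{document}
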